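\documentclass[a4paper]{amsart}
\usepackage{a4wide,mathrsfs,amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sA}{\mathbb{A}}
\newcommand{\sB}{\mathbb{B}}
\newcommand{\sC}{\mathbb{C}}
\newcommand{\sF}{\mathbb{F}}
\newcommand{\sG}{\mathbb{G}}
\newcommand{\sK}{\mathbb{K}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\sU}{\mathbb{U}}
\newcommand{\sW}{\mathbb{W}}
\newcommand{\sX}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\proj}{\mathscr{P}}
\newcommand{\PT}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
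\newcommand{\coNP}{\mathrm{coNP}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\csp}{CSP}

\begin{document}

\title[Symmetries at every complexity]{Symmetries at every complexity:
$\omega$-categorical Constraint Satisfaction Problems in all polynomial-time degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We encode an arbitrary decision problem into an $\omega$-categorical structure with
finite signature whose constraint satisfaction problem (CSP) is polynomial-time
equivalent to it. All structures obtained in this way satisfy one fixed non-trivial set
of height~1 identities. Gillibert, Jonu\v{s}as, Kompatscher, Mottet, and Pinsker had shown
that such identities are compatible with completeness for classes of the form
$\coNP^{\mathcal C}$ and with $\coNP$-intermediate complexity; we show that they are
compatible with every complexity. In particular, if $\PT\neq\NP$, then there are
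$\NP$-intermediate $\omega$-categorical CSPs, which answers an open question. The same
authors constructed an $\omega$-categorical template which satisfies non-trivial height~1
identities locally but not globally. We prove that no such example is a first-order
reduct of a homogeneous structure in a finite signature. Hence topology can be removed
from the height~1 formulation of the infinite-domain dichotomy conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Constraint Satisfaction Problems}
A relational structure $\sA$ with finitely many relations, or \emph{CSP template},
defines a computational problem $\csp(\sA)$: the input is a finite structure in the same
signature, and the question is whether it has a homomorphism to $\sA$. The triangle gives
graph $3$-colouring, and $(\mathbb Q;<)$ gives acyclicity of directed graphs. The
algebraic approach seeks to read off the complexity of this problem from the clone
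$\Pol(\sA)$ of \emph{polymorphisms}, the homomorphisms from finite powers of $\sA$
to $\sA$.

\subsubsection{Finite-domain CSPs}
For finite $\sA$ this programme was completed by Bulatov~\cite{Bul} and
Zhuk~\cite{Zhuk}. If the polymorphisms satisfy a non-trivial set of \emph{height~1 (h1)
identities}, that is, of equations with exactly one function symbol on each side, then
$\csp(\sA)$ is in $\PT$. If not, it is $\NP$-complete. The second case occurs exactly when
there is a \emph{minion homomorphism} from $\Pol(\sA)$ to the clone $\proj$ of projections.

\subsubsection{Infinite-domain CSPs}
Without restrictions on the template, CSPs represent all decision problems up to
polynomial-time Turing equivalence~\cite{BG}. The usual setting for the algebraic approach
is the much smaller class of \emph{$\omega$-categorical} templates, where polymorphisms
still determine the complexity. For a subclass of these, Bodirsky and Pinsker conjectured
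a dichotomy~\cite{BPP}. We state it in the form given in~\cite{BOP,BKOPP}.

\begin{conjecture}\label{conj}
Let the CSP template $\sA$ be a first-order reduct of a finitely bounded homogeneous
structure. If $\Pol(\sA)$ has a uniformly continuous minion homomorphism to $\proj$, then
$\csp(\sA)$ is $\NP$-complete. Otherwise it is in $\PT$.
\end{conjecture}

\subsection{What do symmetries tell us?}
Gillibert, Jonu\v{s}as, Kompatscher, Mottet, and Pinsker~\cite{GJKMP} showed that two
features of the finite case fail for $\omega$-categorical templates. Their results are
our starting point.

\subsubsection{Symmetries and complexity}
By~\cite[Theorem~1.8]{GJKMP}, every class $\coNP^{\mathcal C}$ with complete problems has
one of the form $\csp(\sA)$, where $\sA$ is homogeneous, hence $\omega$-categorical, and
satisfies non-trivial h1~identities. If $\PT\neq\coNP$, such a CSP can also be
$\coNP$-intermediate. Without the identities, these statements are due to Bodirsky and
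Grohe~\cite{BG}. Both constructions represent words by labelled cliques, and the search
for these cliques in an instance is what confines the method to the $\coNP$ side.

Recently Guzm\'an-Pro and Rydval~\cite{GR} used monadic second-order logic to obtain
$\omega$-categorical CSPs complete for the levels $\Sigma_n^{\PT}$ of the polynomial
hierarchy. Bodirsky, Bradley-Williams, Hrushovski, and Spiess~\cite{BBHS} found stable
$\omega$-categorical templates of arbitrarily high complexity. The first half of the
following question is raised in~\cite{GR}, and the second is recorded as open
in~\cite{BBHS}.
\begin{enumerate}[label=(\arabic*)]
\item Which computational problems can be represented as $\omega$-categorical CSPs? Can
such a CSP be $\NP$-intermediate?
\end{enumerate}

\subsubsection{Local and global symmetries}
The tractable case of Conjecture~\ref{conj} says that non-trivial h1~identities hold
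\emph{locally}: on each finite subset of the domain, with identities which may depend on
the subset. By~\cite[Theorem~1.3]{GJKMP}, which builds on an example in an infinite
signature from~\cite{BMOOPW}, an $\omega$-categorical template can have this property
and yet satisfy only trivial h1~identities globally. The following cases of Questions~(2)
and~(3) of~\cite{GJKMP} remained open.
\begin{enumerate}[label=(\arabic*),start=2]
\item In the range of Conjecture~\ref{conj}, do non-trivial local h1~identities imply
non-trivial global ones?
\item In that range, can the identities be taken from one explicit family?
\end{enumerate}

\subsection{Results}

\subsubsection{$\omega$-categorical CSPs of every complexity}
Our main theorem answers Question~(1). A \emph{conjunctive reduction} to a language $L$
either rejects its input or produces a list of words; the input must be a yes-instance
precisely when a list is produced and all its words lie in $L$.

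\begin{theorem}\label{thm:main}
There is a finite non-trivial set $\Sigma$ of h1~identities such that for every language
$L\subseteq\{0,1\}^*$ there is an $\omega$-categorical CSP template $\sA_L$ with the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sA_L$ satisfies $\Sigma$.
\item $L$ has a log-space many-one reduction to $\csp(\sA_L)$.
\item $\csp(\sA_L)$ has a polynomial-time conjunctive reduction to $L$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Each of the following holds with an $\omega$-categorical template $\sA$
satisfying~$\Sigma$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\PT\neq\NP$, then some $\csp(\sA)$ is $\NP$-intermediate.
\item Every complexity class which has complete problems and is closed under
polynomial-time conjunctive reductions has a complete problem $\csp(\sA)$.
\item The CSP of any template whatsoever is polynomial-time many-one equivalent to some
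$\csp(\sA)$.
\end{enumerate}
\end{corollary}

The classes $\coNP^{\mathcal C}$, $\NP^{\mathcal C}$, and $\PT^{\mathcal C}$ all have the
closure property in~(b). Thus (b) covers the classes reached in~\cite{BG,GJKMP,GR}, and
others such as $\Delta_n^{\PT}$ and $\oplus\PT$. One property of the templates
of~\cite{GJKMP} is not carried over: we do not claim that $\sA_L$ is homogeneous in a
finite signature, and we give no bound on its orbit growth.

\subsubsection{From local to global h1 identities}
Our second theorem answers Questions~(2) and~(3) positively. It shows
that~\cite[Theorem~1.3]{GJKMP} cannot be extended to reducts of homogeneous structures in
a finite signature, finitely bounded or not. The finite non-trivial sets $\Theta_k$ of
h1~identities are given in Definition~\ref{def:theta}.

\begin{theorem}\label{thm:global}
Let $k\geq2$, and let $\sA$ be a first-order reduct of a homogeneous structure with
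finitely many relations, all of arity at most $k$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Pol(\sA)$ has no uniformly continuous minion homomorphism to $\proj$.
\item $\Pol(\sA)$ has no minion homomorphism to $\proj$.
\item $\sA$ satisfies $\Theta_k$.
\end{enumerate}
\end{theorem}

The words ``uniformly continuous'' can therefore be deleted from Conjecture~\ref{conj}.
The dependence on $k$ is unavoidable, since no single finite set of h1~identities works
for the whole range of the conjecture~\cite{BMOOPW}. The closest earlier result is due to
Karl and Pinsker~\cite{KP}: for reducts of homogeneous \emph{Ramsey} structures in a finite
signature, every \emph{clone} homomorphism to $\proj$ is uniformly continuous.
Theorem~\ref{thm:global} concerns minion homomorphisms, and needs no Ramsey expansion.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and states the results we quote. In
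Section~\ref{sec:encoding} we construct $\sA_L$ and find its identities. Its complexity is
determined in Section~\ref{sec:complexity}, which ends with the proofs of
Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:global} proves
Theorem~\ref{thm:global} and depends only on Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Relational structures and CSPs}
Structures are relational and at most countable, substructures are induced, and $A$ is the
domain of $\sA$. We regard $\csp(\sA)$ as the class of finite structures with a
homomorphism to $\sA$. A structure is \emph{$\omega$-categorical} if its automorphism group
has finitely many orbits on $n$-tuples for each $n$. It is \emph{homogeneous} if any two
finite tuples satisfying the same atomic formulas lie in the same orbit. A
\emph{first-order reduct} of $\sB$ has domain $B$ and relations definable in $\sB$ without
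parameters.

We put $K:=\{(a,b)\in\Z_3^2\mid a\neq b\}$, so that $\sK_3=(\Z_3;K)$ is the triangle. The
two coordinate maps are denoted by $\lambda,\rho\colon K\to\Z_3$.

\subsection{Identities}
The coordinates of an operation may be indexed by any non-empty finite set. For
$f\colon B^I\to A$ and $\pi\colon I\to J$, the \emph{minor} $f^\pi\colon B^J\to A$ is given
by $f^\pi(x):=f(x\circ\pi)$. Note that $(f^\pi)^\sigma=f^{\sigma\pi}$. An \emph{h1~identity}
is a formal equation $f^\pi=g^\sigma$, and an \emph{h1~condition} is a finite set of these.
A structure \emph{satisfies} a condition if its symbols can be interpreted by polymorphisms
so that all equations hold. The condition is \emph{trivial} if this can be done with members
of $\proj$, the projections on a two-element set. Equivalently, one can select a
coordinate $i_f$ of each symbol $f$ so that $\pi(i_f)=\sigma(i_g)$ for each equation
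$f^\pi=g^\sigma$.

A \emph{minion homomorphism} $\xi\colon\Pol(\sA)\to\proj$ is a map which preserves arities
and commutes with taking minors. If one exists, then $\sA$ satisfies only trivial
h1~conditions. It is \emph{uniformly continuous} if, in each arity, $\xi(f)$ is determined
by the restriction of $f$ to a fixed finite set. Structures with homomorphisms in both
directions, called \emph{homomorphically equivalent}, satisfy the same
h1~conditions~\cite{BOP}. We need a standard compactness lemma.

\begin{lemma}\label{lem:compact}
Let $\sA$ be $\omega$-categorical and let $\Sigma$ be an h1~condition. Suppose that for each
finite substructure $\sF$ of $\sA$, the equations of $\Sigma$ have a solution consisting of
homomorphisms from powers of $\sF$ to $\sA$. Then $\sA$ satisfies $\Sigma$.
\end{lemma}

\begin{proof}
Exhaust $\sA$ by finite substructures $\sF_1\subseteq\sF_2\subseteq\cdots$. The group
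$\Aut(\sA)$ acts on the solutions over $\sF_n$ by composition from the left, with finitely
many orbits. By K\H{o}nig's lemma there is a sequence of orbits, one for each $n$, which is
compatible with restriction. Applying automorphisms, we successively choose representatives
which extend one another. Their union is a solution over $\sA$.
\end{proof}

\subsection{Model-complete cores}
An $\omega$-categorical structure is a \emph{model-complete core} if each endomorphism agrees
on each finite set with some automorphism. The next statement combines the existence of
cores~\cite{Bod} and the theorem of Barto and Pinsker~\cite{BP} with~\cite{BOP}.

\begin{theorem}\label{thm:BP}
Let $\sA$ be $\omega$-categorical, and suppose that $\Pol(\sA)$ has no uniformly continuous
minion homomorphism to $\proj$. Then $\sA$ is homomorphically equivalent to an
$\omega$-categorical model-complete core $\sC$ which has a polymorphism $s\colon C^K\to C$
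and endomorphisms $u,v$ satisfying the pseudo-Siggers identity
$u\circ s^\lambda=v\circ s^\rho$.
\end{theorem}

\subsection{Existence of $\omega$-categorical templates}
An \emph{$n$-pointed structure} is a finite structure with $n$ distinguished elements, not
necessarily distinct. For $n$-pointed $\sX$ and $\sU$, we obtain $\sX\oplus\sU$ from their
disjoint union by identifying the two $i$-th distinguished elements for each $i$. Given a
class $\cK$ of finite structures, write $\sX\sim_n\sX'$ if
\[
\sX\oplus\sU\in\cK\iff\sX'\oplus\sU\in\cK\qquad\text{for all $n$-pointed }\sU .
\]
The following criterion is usually phrased with primitive positive formulas in place of
pointed structures; see also~\cite[Section~4.1]{BKR}.

\begin{theorem}[Bodirsky, Hils, Martin~\cite{BHM}]\label{thm:BHM}
Let $\cK$ be a non-empty class of finite structures in a finite signature which is closed
under disjoint unions and contains every finite structure with a homomorphism to one of its
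members. If $\sim_n$ has finitely many classes for every $n$, then $\cK=\csp(\sA)$ for some
$\omega$-categorical $\sA$.
\end{theorem}

\subsection{Strategies}
An \emph{$r$-strategy} from $\sX$ to $\sF$ is a non-empty set $\cH$ of homomorphisms from
substructures of $\sX$ with at most $r$ elements to $\sF$, subject to two requirements.
First, $\cH$ is closed under restriction. Second, if $p\in\cH$ is defined on fewer than $r$
elements and $x\in X$, then some extension of $p$ in $\cH$ is defined at $x$. The strategy is
\emph{$q$-valued} if each $x\in X$ receives at most $q$ different values from the members of
$\cH$. The fact that $3$-colourability does not have bounded width reads as follows.

\begin{theorem}[see Feder and Vardi~\cite{FV}]\label{thm:FV}
For every $r$ there is a finite graph which is not $3$-colourable but has an $r$-strategy to
$\sK_3$.
\end{theorem}

\section{The encoding}\label{sec:encoding}

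Fix $L\subseteq\{0,1\}^*$. As in~\cite{BG,GJKMP}, a word will be represented by a labelled
path inside a clique. Cliques are useful because no cut divides them, which leads to
$\omega$-categoricity; but they are hard to find. We therefore impose our constraints on a
larger family of \emph{solid} sets. These come in levels $j=0,1,2,\dots$ and have the
following features.
\begin{itemize}
\item A solid set of level $j$ carries a colouring with $2^j$ colours, which certifies that
no cut of size at most $j$ divides it.
\item The constraint at level $j$ requires the colouring for level $j+1$ to exist. By
induction, homomorphisms into yes-instances cannot merge colours, and so they preserve
solidity.
\item The solid sets of level $j$ are covered by polynomially many of them, provided the
constraints of lower levels hold. This is shown in Section~\ref{sec:complexity}.
\end{itemize}

\subsection{Solid sets}
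Identify the set $\Z_{2^j}$ with the vector space $\Z_2^j$ by means of binary digits. A
\emph{$j$-test} is a subset of $\Z_{2^j}$ which is the whole space or an affine hyperplane.
We use three facts.
\begin{enumerate}[label=(T\arabic*)]
\item There are fewer than $2^{j+1}$ $j$-tests, each of size at least $2^{j-1}$.
\item For $i\leq j$, the preimage of an $i$-test under reduction modulo $2^i$ is a $j$-test.
\item Every subset of $\Z_{2^j}$ of size at most $j$ is disjoint from some $j$-test.
\end{enumerate}
For (T2), note that reduction forgets digits and is thus a surjective linear map. For (T3),
a non-empty set of at most $j$ points lies in an affine hyperplane, whose complement is again
an affine hyperplane.

Let $\theta$ be the signature with unary symbols $\iota,\tau$ and binary symbols
$H_0,H_1,E$. Let $\sX$ be a finite $\theta$-structure. Two elements are \emph{adjacent} if
some binary relation holds between them in some order. Connectedness of a subset refers to
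the graph it induces. A set $Z\subseteq Y$ \emph{dominates} $Y$ if each element of
$Y\setminus Z$ is adjacent to an element of $Z$.

A \emph{run} in $Y\subseteq X$ of \emph{length} $m\geq0$ with \emph{label} $w\in\{0,1\}^m$ is
a sequence $y_0,\dots,y_m$ in $Y$, repetitions allowed, with $y_0\in\iota^{\sX}$ and
$(y_{i-1},y_i)\in H_{w_i}^{\sX}$ for $1\leq i\leq m$. We say that $Y$
\begin{itemize}
\item \emph{spells} $w$ if some run in $Y$ with label $w$ ends in $\tau^{\sX}$;
\item is \emph{rooted} if each of its elements is the end of a run in $Y$;
\item is \emph{$j$-graded} if any two runs in $Y$ with the same end have the same length
modulo $2^j$.
\end{itemize}
If $Y$ is rooted and $j$-graded, the lengths of runs define a \emph{colouring}
$c_j^Y\colon Y\to\Z_{2^j}$. For a $j$-test $D$ we then write $Y_D:=(c_j^Y)^{-1}(D)$.

\begin{definition}\label{def:solid}
Let $j\geq0$ and $Y\subseteq X$.
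\begin{enumerate}[label=(\alph*)]
\item $Y$ is \emph{$j$-solid} if it is rooted and $j$-graded, $c_j^Y$ is surjective, and for
every $j$-test $D$ the set $Y_D$ is connected and dominates $Y$.
\item $Y$ is \emph{$j$-good} if it is $(j+1)$-graded, it spells at most one word of length
less than $2^{j+1}$, and this word, if it exists, belongs to $L$.
\end{enumerate}
The structure $\sX$ is \emph{correct at level $j$} if all its $j$-solid subsets are $j$-good.
We let $\cK_L$ be the class of finite $\theta$-structures which are correct at all levels.
\end{definition}

Both properties of $Y$ depend only on the substructure it induces. Subsets of $j$-good sets
are $j$-good, and by (T2) every $(j+1)$-solid set is $j$-solid.

\begin{lemma}\label{lem:cut}
Let $X=X_1\cup X_2$, where $|X_1\cap X_2|\leq j$ and no element of $X_1\setminus X_2$ is
adjacent to one of $X_2\setminus X_1$. Then every $j$-solid set $Y$ is contained in $X_1$ or
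in $X_2$.
\end{lemma}

\begin{proof}
By (T3) there is a $j$-test $D$ such that $Y_D$ misses $X_1\cap X_2$. Being connected, $Y_D$
lies on one side, say in $X_1\setminus X_2$. Since it dominates $Y$, we get $Y\subseteq X_1$.
\end{proof}

\subsection{Homomorphisms and strategies}
The next lemma will give both the closure property required by Theorem~\ref{thm:BHM} and the
identities.

\begin{lemma}\label{lem:strategy}
Let $q\geq1$, let $\sF\in\cK_L$, and let $\sX$ be a finite $\theta$-structure with a
$q$-valued $(2q+1)$-strategy $\cH$ to $\sF$. Then $\sX\in\cK_L$.
\end{lemma}

\begin{proof}
Let $Y\subseteq X$ be $j$-solid. For $p\in\cH$ defined on at most $2q-1$ elements and for
$y\in Y$, put
\[
V_p(y):=\{a\in F\mid p\cup\{(y,a)\}\in\cH\}.
\]
Then $1\leq|V_p(y)|\leq q$. For $S\subseteq Y$, let $V_p(S):=\bigcup_{y\in S}V_p(y)$. If
$a\in V_p(y)$ and $y'\in Y$, we can extend $p\cup\{(y,a)\}$ to $y'$ and then restrict it
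again. Repeating this gives the following \emph{lifting property}. For any sequence
$y_0,\dots,y_m$ in $Y$ there are $a_i\in V_p(y_i)$ such that the unary relations of the terms,
and the binary relations between consecutive terms, are preserved. Moreover, either $a_0$ or
$a_m$ may be prescribed.

We first find $p$ such that $V_p(Y_D)$ is connected for every $j$-test $D$. Choose an element
$y_b\in Y$ of each colour $b\in\Z_{2^j}$, and call $\sum_b|V_p(y_b)|$ the \emph{weight} of
$p$. It lies between $2^j$ and $q2^j$. Start with the empty map. Suppose that the current $p$
is defined on at most $2q-2$ elements and that some $V_p(Y_D)$ is disconnected. Pick
$z\in Y_D$ and $a\in V_p(z)$, and pass to $p':=p\cup\{(z,a)\}$. Then
$V_{p'}(y)\subseteq V_p(y)$ for all $y\in Y$.

For $y\in Y_D$ this inclusion is strict. Indeed, $Y_D$ is connected, so lifting its paths
with respect to $p$ shows that $V_p(y)$ meets every component of $V_p(Y_D)$. Lifting a path
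from $y$ to $z$ with respect to $p'$ shows that $V_{p'}(y)$ lies in the component of $a$,
because $V_{p'}(z)=\{a\}$. Hence the weight drops by at least $|D|\geq2^{j-1}$. This cannot
happen $2q-1$ times, so the process stops at a map $p$ as required.

Let $Z:=V_p(Y)$. For $a\in V_p(y)$, every run in $Y$ ending in $y$ lifts to a run in $Z$ with
the same label ending in $a$. In particular $Z$ is rooted, and it is trivially $0$-graded.
Suppose that $Z$ is $i$-graded, where $i\leq j$. Lifting runs gives $c_i^Z(a)=c_i^Y(y)$
whenever $a\in V_p(y)$. Thus $c_i^Z$ is surjective, and for each $i$-test $D$ we have
$Z_D=V_p(Y_{D'})$, where $D'$ is the $j$-test provided by (T2). This set is connected by the
choice of $p$. It dominates $Z$ by the lifting property, as $Y_{D'}$ dominates $Y$. So $Z$ is
$i$-solid. Since $\sF\in\cK_L$, it is $i$-good, and in particular $(i+1)$-graded.

By induction, $Z$ is $j$-good. Two runs in $Y$ with a common end lift to two runs in $Z$ with
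a common end, and every word spelled by $Y$ is spelled by $Z$. Hence $Y$ is $j$-good.
\end{proof}

\subsection{The template}
Only finitely many levels interact across a cut of given size. For these we use the argument
by which Bodirsky, Kn\"auer, and Rudolph~\cite{BKR} obtain templates from monadic
second-order logic (MSO).

\begin{proposition}\label{prop:template}
There is an $\omega$-categorical $\theta$-structure $\sA_L$ with $\csp(\sA_L)=\cK_L$.
\end{proposition}

\begin{proof}
We verify the hypotheses of Theorem~\ref{thm:BHM}. Structures whose relations are empty have
no solid sets, so they lie in $\cK_L$. Closure under disjoint unions follows from
Lemma~\ref{lem:cut}. The restrictions of a homomorphism to sets of size at most $3$ form a
$1$-valued $3$-strategy, so the other closure property follows from
Lemma~\ref{lem:strategy}.

For fixed $j$, correctness at level $j$ is expressible in MSO. Indeed, $y$ is the end of a
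run in $Y$ of length $b$ modulo a fixed $m$ if and only if $y\in U_b$ for every family
$(U_a)_{a\in\Z_m}$ of subsets of $Y$ such that $Y\cap\iota\subseteq U_0$ and all $H_0$- and
$H_1$-successors in $Y$ of elements of $U_a$ lie in $U_{a+1}$. Connectedness and domination
are expressible, and only finitely many tests and words are involved.

Fix $n$, and let $\varphi$ be an MSO sentence, of quantifier rank $\ell$ say, expressing
correctness at all levels $j<n$. Up to isomorphism there are finitely many $n$-pointed
structures $\sS$ all of whose elements are distinguished. Associate with an $n$-pointed
$\sX$ the following data:
\begin{enumerate}[label=(\alph*)]
\item the MSO formulas of quantifier rank at most $\ell$ true of its distinguished tuple;
\item the set of those $\sS$ as above for which $\sX\oplus\sS$ is correct at all levels
$j\geq n$.
\end{enumerate}
There are finitely many possibilities for these data. It remains to show that $\sX\sim_n\sX'$
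whenever $\sX$ and $\sX'$ have the same data. Let $\sU$ be $n$-pointed.

By (a), the structures $\sX\oplus\sU$ and $\sX'\oplus\sU$ agree on $\varphi$. This is the
usual composition property of MSO: in the Ehrenfeucht--Fra\"iss\'e game, Duplicator follows
her winning strategy on $\sX,\sX'$ and copies the moves on $\sU$.

By (a) again, the distinguished elements induce the same pointed structure $\sS$ in
$\sX\oplus\sU$ and in $\sX'\oplus\sU$. The images of $X$ and $U$ in $\sX\oplus\sU$ induce
copies of $\sX\oplus\sS$ and $\sS\oplus\sU$, and they share at most $n$ elements. By
Lemma~\ref{lem:cut}, $\sX\oplus\sU$ is correct at all levels $j\geq n$ if and only if both
$\sX\oplus\sS$ and $\sS\oplus\sU$ are. The same holds for $\sX'$, and (b) completes the proof.
\end{proof}

\subsection{The identities}
For a finite graph $\sG$, let $\Sigma_{\sG}$ be the following h1~condition
from~\cite{BMOOPW}. It has a symbol $f_u$ with coordinates $\Z_3$ for each vertex $u$, a
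symbol $g_e$ with coordinates $K$ for each edge $e=(u,v)$, and the equations
\[
f_u=g_e^\lambda,\qquad f_v=g_e^\rho .
\]
A solution in projections yields a $3$-colouring of $\sG$. By Theorem~\ref{thm:FV} we may fix
a graph $\sG$ which is not $3$-colourable and has a $28$-strategy $\mathcal S$ to $\sK_3$. Then
$\Sigma:=\Sigma_{\sG}$ is non-trivial and independent of $L$. For a related use of pebble games
to obtain identities, see~\cite{BR}.

\begin{proposition}\label{prop:identities}
The template $\sA_L$ satisfies $\Sigma$.
\end{proposition}

\begin{proof}
Let $\sF$ be a finite substructure of $\sA_L$, so that $\sF\in\cK_L$. Take the disjoint union
of a copy $\{u\}\times\sF^{\Z_3}$ for each vertex and a copy $\{e\}\times\sF^K$ for each edge
of $\sG$, and call its elements \emph{names}. Let $\sX$ be the quotient obtained by
identifying
\[
(u,x)\text{ with }(e,x\circ\lambda)\quad\text{and}\quad(v,x)\text{ with }(e,x\circ\rho)
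\]
for all edges $e=(u,v)$ and all $x\in F^{\Z_3}$. A homomorphism $\sX\to\sA_L$ gives a solution
of $\Sigma$ over $\sF$. By Lemmas~\ref{lem:compact} and~\ref{lem:strategy}, it suffices to find
a $6$-valued $13$-strategy from $\sX$ to $\sF$.

The \emph{support} of a name $(u,x)$ is $\{u\}$, and that of $((u,v),x)$ is $\{u,v\}$. A map
$s\in\mathcal S$ defined on the support assigns to the name the \emph{value} $x(s(u))$ or
$x(s(u),s(v))$, respectively. Directly identified names receive the same value from any $s$
defined on both supports.

The same is true for the ends of a chain $\nu_0,\dots,\nu_m$ of direct identifications. To see
this, restrict $s$ to the supports of $\nu_0$ and $\nu_m$. For $i=1,\dots,m$, extend the current
map within $\mathcal S$ to the support of $\nu_i$, and then restrict it to the supports of
$\nu_i$ and $\nu_m$. At each step $\nu_i$ receives the value that $\nu_{i-1}$ had, while the
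value of $\nu_m$ never changes.

Thus each $s\in\mathcal S$ induces a partial map $\hat s$ from $X$ to $F$, and extending $s$
extends $\hat s$. Let $\cH$ consist of the restrictions of these maps to at most $13$ elements.
Each $p\in\cH$ is a restriction of some $\hat s$ with $s$ defined on at most $26$ vertices, and
this $s$ can be extended to any one further support. Three things follow. First, $\cH$ has the
extension property. Second, $p$ is a homomorphism, since a related tuple of $\sX$ comes from a
related tuple in a single copy, and on each copy evaluation is a projection. Third, every value
of an element of $X$ is among the at most six entries of any fixed name for it.
\end{proof}

\section{Constraint Satisfaction Problems of every complexity}\label{sec:complexity}

\subsection{Encoding words}
For $w\in\{0,1\}^m$, let $\sW_w$ be the $\theta$-structure on $\{0,\dots,m\}$ with
$\iota=\{0\}$, $\tau=\{m\}$, $H_b=\{(i-1,i)\mid w_i=b\}$ for $b\in\{0,1\}$, and $E$ the full
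binary relation.

\begin{lemma}\label{lem:words}
We have $\sW_w\in\cK_L$ if and only if $w\in L$.
\end{lemma}

\begin{proof}
Every subset is $j$-graded for all $j$ and spells no word other than $w$. So $w\in L$ implies
$\sW_w\in\cK_L$. Conversely, choose $j$ with $2^j\leq m+1<2^{j+1}$. The whole domain is
$j$-solid, since all colours occur and any two elements are adjacent. It spells $w$, so it is
$j$-good only if $w\in L$.
\end{proof}

\subsection{Finding the solid sets}
Let $\sX$ be a finite $\theta$-structure with $N\geq1$ elements. We search for its solid sets by
repeatedly splitting $X$ into overlapping pieces, whose number is controlled by a potential. For
a $j$-graded set $Y$ and $a\in\Z_{2^j}$, let $n_a(Y)$ be the number of ends of runs in $Y$ of
length $a$ modulo $2^j$, and put
\[
\Phi_j(Y):=\prod_{a\in\Z_{2^j}}n_a(Y)^{2/2^j}.
\]
This number is either $0$ or at least $1$. It is monotone in $Y$ and positive on $j$-solid sets.
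If it is positive, then $2^j\leq N$. Moreover,
\begin{equation}\label{eq:levels}
\Phi_0(X)\leq N^2,\qquad\text{and}\qquad
\Phi_{j+1}(Y)\leq\Phi_j(Y)\ \text{ if $Y$ is $(j+1)$-graded.}
\end{equation}
The second inequality holds because each count modulo $2^j$ is replaced by two counts which are
no larger, while the exponent is halved.

\begin{lemma}\label{lem:split}
Let $Y$ be $j$-graded with $\Phi_j(Y)>0$. In time polynomial in $N$ one can decide whether $Y$ is
$j$-solid and, if it is not, compute proper subsets $Y_1,\dots,Y_r$ of $Y$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item every $j$-solid subset of $Y$ is contained in some $Y_i$;
\item $\sum_i\Phi_j(Y_i)\leq\Phi_j(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ends of runs and their lengths modulo $2^j$ are found by a reachability search in
$Y\times\Z_{2^j}$. If $Y$ is not rooted, take $r=1$ and let $Y_1$ be the set of ends of runs in
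$Y$.

Now let $Y$ be rooted. Its colouring is surjective because $\Phi_j(Y)>0$. By (T1) there are fewer
than $2N$ tests to check. If $Y$ is not $j$-solid, we find a test $D$ such that $Y_D$ is
disconnected or does not dominate $Y$. Let $C_1,\dots,C_r$ be the components of $Y_D$, and let
$Y_i$ consist of $C_i$ and its neighbours in $Y$. Then $Y_i\cap Y_D=C_i$, and in either case
each $Y_i$ is a proper subset of $Y$.

If $Z\subseteq Y$ is $j$-solid, then $c_j^Z$ is the restriction of $c_j^Y$. The connected set
$Z_D$ therefore lies in some $C_i$. It dominates $Z$, so $Z\subseteq Y_i$. This proves (i).

For (ii), put $x_{i,a}:=n_a(Y_i)/n_a(Y)\in[0,1]$. For $a\in D$, the elements counted by $n_a(Y_i)$
lie in $C_i$, so $\sum_ix_{i,a}\leq1$. By (T1) we have $2/2^j\geq1/|D|$. The inequality of
arithmetic and geometric means gives
\[
\sum_i\frac{\Phi_j(Y_i)}{\Phi_j(Y)}
\leq\sum_i\prod_{a\in D}x_{i,a}^{2/2^j}
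\leq\sum_i\prod_{a\in D}x_{i,a}^{1/|D|}
\leq\frac1{|D|}\sum_{a\in D}\sum_ix_{i,a}\leq1.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:algorithm}
The class $\cK_L$ has a polynomial-time conjunctive reduction to $L$.
\end{proposition}

\begin{proof}
There are no $j$-solid sets when $2^j>N$. We treat the levels $j=0,\dots,\lfloor\log_2N\rfloor$
in turn. At level $j$ we maintain a list of subsets of $X$ with the following invariant:
\begin{quote}
all members are $j$-graded, every $j$-solid subset of $X$ is contained in a member, and the values
of $\Phi_j$ on the members sum to at most $N^2$.
\end{quote}
For $j=0$ we start with the single member $X$.

Discard all members with $\Phi_j=0$, as they have no $j$-solid subsets. At most $N^2$ members
remain. Replace each member which is not $j$-solid by the sets from Lemma~\ref{lem:split}. Both
steps preserve the invariant. Repeat them until all members are $j$-solid. The largest size of a
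member which is not $j$-solid decreases in each round, so there are at most $N+1$ rounds.

Since goodness passes to subsets, $\sX$ is now correct at level $j$ if and only if all members are
$j$-good. For each member $Y$ we check whether it is $(j+1)$-graded, by a reachability search in
$Y\times\Z_{2^{j+1}}$. We also determine whether it spells no word, one word, or several words of
length less than $2^{j+1}\leq2N$. For this we compute, by recursion on $m<2^{j+1}$, the labels of
the runs of length $m$ ending in each $y\in Y$, keeping only two labels whenever there are more.
This suffices because appending a letter keeps distinct labels distinct.

If some member is not $(j+1)$-graded or spells several such words, we reject. Otherwise we record
the words found and proceed to level $j+1$ with the same list. The invariant persists
by~\eqref{eq:levels} and because $(j+1)$-solid sets are $j$-solid. If we never reject, then
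$\sX\in\cK_L$ if and only if all recorded words lie in $L$.
\end{proof}

\subsection{The complexity results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\sA_L$ from Proposition~\ref{prop:template}. Item~(i) is
Proposition~\ref{prop:identities}. Item~(ii) follows from Lemma~\ref{lem:words}, as
$w\mapsto\sW_w$ is computable in logarithmic space. Item~(iii) is
Proposition~\ref{prop:algorithm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) By Ladner's theorem~\cite{Lad}, if $\PT\neq\NP$ then some $L\in\NP\setminus\PT$ is not
$\NP$-hard under polynomial-time Turing reductions. Since $\NP$ is closed under polynomial-time
conjunctive reductions, $\csp(\sA_L)$ is in $\NP$. It is not in $\PT$ by
Theorem~\ref{thm:main}(ii), and not $\NP$-hard by Theorem~\ref{thm:main}(iii).

(b) Apply Theorem~\ref{thm:main} to a complete language.

(c) Let $\sB$ be a template. If $\csp(\sB)$ has no no-instances, use a one-element structure with
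full relations. Otherwise let $L$ be the set of binary encodings of members of $\csp(\sB)$. Then
$\csp(\sB)$ many-one reduces to $\csp(\sA_L)$. For the converse, run the conjunctive reduction. If
it rejects, or lists a word which encodes no structure, output a fixed no-instance. Otherwise output
the disjoint union of the encoded structures, or a fixed yes-instance if the list is empty.
\end{proof}

\section{Height 1 identities: from local to global}\label{sec:global}

We turn to Theorem~\ref{thm:global}. Two earlier ideas enter the proof. Barto, Kompatscher,
Ol\v{s}\'ak, Van Pham, and Pinsker~\cite{BKOPP} obtained \emph{local} h1~identities from the
pseudo-Siggers identity by composing polymorphisms and counting orbits. We replace the counting by a
partition theorem, so that the identities no longer depend on the finite set. This step follows the
idea behind Macpherson's theorem that a homogeneous structure in a finite relational signature
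interprets no infinite group~\cite{Mac}: the $k$-element parts of a $(k+1)$-tuple cannot reveal
whether its sum is zero. The configuration we use is familiar from multi-party communication
complexity~\cite{CFL}.

\subsection{The zero-sum identities}
Fix $k\geq2$. Let $Q:=\Z_3^{k+1}$, with standard basis $\mathbf e_0,\dots,\mathbf e_k$ and coordinate
maps $\pi_0,\dots,\pi_k$. Put $\sigma:=\pi_0+\dots+\pi_k$ and $Q_0:=\sigma^{-1}(0)$. We also write
$\pi_i$ for its restriction to $Q_0$.

\begin{definition}\label{def:theta}
The h1~condition $\Theta_k$ has a symbol $g$ with coordinates $K$, symbols $f_1,f_2$ with coordinates
$Q$, and symbols $h_1,h_2$ with coordinates $Q_0$. Its equations are
\[
g^\lambda=f_1^\sigma,\qquad g^\rho=f_2^\sigma,\qquad
f_1^{\pi_i}=h_1^{\pi_i},\qquad f_2^{\pi_i}=h_2^{\pi_i}\qquad(0\leq i\leq k).
\]
\end{definition}

\begin{lemma}\label{lem:nontrivial}
The condition $\Theta_k$ is non-trivial.
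\end{lemma}

\begin{proof}
Consider a solution in projections. By the last two groups of equations, $f_1$ and $f_2$ select the
same vectors as $h_1$ and $h_2$, respectively. These vectors have sum $0$. By the first two equations,
$g$ selects $(0,0)$, which is not in $K$.
\end{proof}

\subsection{Iterating a pseudo-Siggers polymorphism}
Let $\sC,s,u,v$ be as in Theorem~\ref{thm:BP}. For polymorphisms $f,f'$ of $\sC$ with the same
coordinates, write $f\approx f'$ if for each finite $F\subseteq C$ there is $\alpha\in\Aut(\sC)$ such
that $\alpha\circ f=f'$ on arguments from $F$. This is an equivalence relation. Since $\sC$ is a
model-complete core, $e\circ f\approx f$ for each endomorphism $e$. On a power of $K$, let $\lambda_m$
denote the map $\omega\mapsto\lambda(\omega_m)$.

\begin{lemma}\label{lem:iterate}
For each $N\geq1$ there is a polymorphism $t$ of $\sC$ with coordinates $K^N$ and the following
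property. For every non-empty $\Lambda\subseteq\{1,\dots,N\}$ there is $\delta\colon K^N\to K$ such that
\[
\lambda\delta=\sum_{m\in\Lambda}\lambda_m\qquad\text{and}\qquad t^{\lambda\delta}\approx t^{\rho\delta}.
\]
\end{lemma}

\begin{proof}
Let $t_0$ be the identity. Define $t_n$, with coordinates $K^n=K^{n-1}\times K$, by
\[
t_n(x):=s\Bigl(\bigl(t_{n-1}(x(\cdot,\varepsilon))\bigr)_{\varepsilon\in K}\Bigr),
\]
and put $t:=t_N$. Given $\Lambda$, let $n:=\max\Lambda$ and
$b:=\sum_{m\in\Lambda\setminus\{n\}}\lambda_m\colon K^{n-1}\to\Z_3$. Define $\gamma\colon K^n\to K$ by
\[
\gamma(\omega,\varepsilon):=\bigl(b(\omega)+\lambda(\varepsilon),\ b(\omega)+\rho(\varepsilon)\bigr).
\]
For $x\in C^{\Z_3}$, let $y\in C^{\Z_3}$ be given by $y(a):=t_{n-1}(x\circ(b+a))$. Then
$t_n^{\lambda\gamma}(x)=s^\lambda(y)$ and $t_n^{\rho\gamma}(x)=s^\rho(y)$. Hence
$u\circ t_n^{\lambda\gamma}=v\circ t_n^{\rho\gamma}$, and so $t_n^{\lambda\gamma}\approx t_n^{\rho\gamma}$.

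Let $\delta$ apply $\gamma$ to the first $n$ entries of its argument. Then $\lambda\delta$ is the required
sum. With the endomorphism $e(a):=s(a,\dots,a)$ we have $t^\delta=e^{N-n}\circ t_n^\gamma$, where
$e^{N-n}$ is the $(N-n)$-fold iterate. Therefore
$t^{\lambda\delta}\approx t_n^{\lambda\gamma}\approx t_n^{\rho\gamma}\approx t^{\rho\delta}$.
\end{proof}

\subsection{The global identities}
We use the Hales--Jewett theorem~\cite{HJ}: for every $r$ there is $N$ such that each colouring of
$\{0,\dots,k\}^N$ with $r$ colours has a monochromatic \emph{line}. A line consists of words
$w^0,\dots,w^k$ which agree outside some non-empty set $\Lambda$ of positions, where $w^i$ has the letter
$i$ at all positions in $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Lemma~\ref{lem:nontrivial} shows that (iii) implies (ii), and clearly (ii) implies (i). Assume (i). Let
$\sB$ be the homogeneous structure of which $\sA$ is a reduct. As the signature of $\sB$ is finite, both
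structures are $\omega$-categorical. Take $\sC$ from Theorem~\ref{thm:BP}, with homomorphisms
$\varphi\colon\sC\to\sA$ and $\psi\colon\sA\to\sC$. It suffices to show that $\sC$ satisfies $\Theta_k$.

Say that two tuples over $C$ with the same finite index set have the same \emph{pattern} if their images
under $\varphi$ satisfy the same atomic formulas in $\sB$. We note three properties.
\begin{enumerate}[label=(P\arabic*)]
\item For each finite index set there are finitely many patterns.
\item The pattern of a tuple is determined by the patterns of its subtuples of length at most $k$.
\item Tuples $c,c'$ with the same pattern lie in the same orbit of $\Aut(\sC)$.
\end{enumerate}
The first two follow from the assumptions on the signature of $\sB$. For (P3), homogeneity gives
$\eta\in\Aut(\sB)\subseteq\Aut(\sA)$ with $\eta\varphi(c)=\varphi(c')$. Thus
$\psi\eta\varphi(c)=\psi\varphi(c')$, and the endomorphisms $\psi\eta\varphi$ and $\psi\varphi$ of $\sC$
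preserve orbits.

Fix a non-empty finite $F\subseteq C$, and put $J:=\{0,\dots,k\}\times F^{\Z_3}$. Choose $N$ by the
Hales--Jewett theorem, with $r$ the number of patterns on $J$, and take $t$ from
Lemma~\ref{lem:iterate}. For a map $z\colon K^N\to Q$, define the tuple
\[
\langle z\rangle:=\bigl(t^{\pi_iz}(x)\bigr)_{(i,x)\in J}.
\]
For $w\in\{0,\dots,k\}^N$, let
\[
z_w:=\sum_{m=1}^N\lambda_m\cdot(\mathbf e_0-\mathbf e_{w_m})\colon K^N\to Q_0 .
\]
Colour $w$ by the pattern of $\langle z_w\rangle$. Let $w^0,\dots,w^k$ be a monochromatic line with set of
varying positions $\Lambda$, and put $d:=\sum_{m\in\Lambda}\lambda_m$. The map
\[
z:=z_{w^i}+d\cdot\mathbf e_i\colon K^N\to Q
\]
does not depend on $i$. It satisfies $\sigma z=d$, and $\pi_lz=\pi_lz_{w^i}$ whenever $l\neq i$.

Any set of at most $k$ indices in $J$ omits some $i\in\{0,\dots,k\}$ from its first components. On such a
set, $\langle z\rangle$ coincides with $\langle z_{w^i}\rangle$, which has the same pattern as
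$\langle z_{w^0}\rangle$. By (P2) and (P3), there is $\alpha\in\Aut(\sC)$ with
$\alpha\langle z_{w^0}\rangle=\langle z\rangle$. Lemma~\ref{lem:iterate} provides $\delta\colon K^N\to K$ and
$\beta\in\Aut(\sC)$ such that $\lambda\delta=d$ and $\beta\circ t^d=t^{\rho\delta}$ on arguments from $F$. Set
\[
g:=t^\delta,\qquad f_1:=t^z,\qquad h_1:=\alpha\circ t^{z_{w^0}},\qquad
f_2:=\beta\circ f_1,\qquad h_2:=\beta\circ h_1,
\]
where $z_{w^0}$ is regarded as a map into $Q_0$. On arguments from $F$ we have
\[
g^\lambda=t^d=f_1^\sigma,\qquad g^\rho=\beta\circ t^d=f_2^\sigma,\qquad
f_1^{\pi_i}=t^{\pi_iz}=\alpha\circ t^{\pi_iz_{w^0}}=h_1^{\pi_i}.
\]
Composing the last equations with $\beta$ gives $f_2^{\pi_i}=h_2^{\pi_i}$. So $\Theta_k$ has a solution over
every finite substructure of $\sC$, and Lemma~\ref{lem:compact} shows that $\sC$ satisfies $\Theta_k$.
\end{proof}

\begin{thebibliography}{99}

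\bibitem{BKOPP} L.~Barto, M.~Kompatscher, M.~Ol\v{s}\'ak, T.~Van Pham, and M.~Pinsker.
Equations in oligomorphic clones and the constraint satisfaction problem for $\omega$-categorical
structures. \emph{J. Math. Log.} 19, 2019.

\bibitem{BOP} L.~Barto, J.~Opr\v{s}al, and M.~Pinsker.
The wonderland of reflections. \emph{Israel J. Math.} 223, 2018.

\bibitem{BP} L.~Barto and M.~Pinsker.
Topology is irrelevant (in a dichotomy conjecture for infinite domain constraint satisfaction
problems). \emph{SIAM J. Comput.} 49, 2020.

\bibitem{Bod} M.~Bodirsky.
Cores of countably categorical structures. \emph{Log. Methods Comput. Sci.} 3, 2007.

\bibitem{BBHS} M.~Bodirsky, D.~Bradley-Williams, E.~Hrushovski, and C.~Spiess.
A non-dichotomy for CSPs of stable $\omega$-categorical structures. arXiv:2610.19940, 2026.

\bibitem{BG} M.~Bodirsky and M.~Grohe.
Non-dichotomies in constraint satisfaction complexity. \emph{Proc. ICALP}, 2008.

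\bibitem{BHM} M.~Bodirsky, M.~Hils, and B.~Martin.
On the scope of the universal-algebraic approach to constraint satisfaction.
\emph{Log. Methods Comput. Sci.} 8, 2012.

\bibitem{BKR} M.~Bodirsky, S.~Kn\"auer, and S.~Rudolph.
Datalog-expressibility for monadic and guarded second-order logic. \emph{Proc. ICALP}, 2021.
arXiv:2010.05677.

\bibitem{BMOOPW} M.~Bodirsky, A.~Mottet, M.~Ol\v{s}\'ak, J.~Opr\v{s}al, M.~Pinsker, and R.~Willard.
$\omega$-categorical structures avoiding height~1 identities. \emph{Trans. Amer. Math. Soc.} 374, 2021.

\bibitem{BPP} M.~Bodirsky, M.~Pinsker, and A.~Pongr\'acz.
Projective clone homomorphisms. \emph{J. Symb. Log.} 86, 2021.

\bibitem{BR} M.~Bodirsky and J.~Rydval.
On the descriptive complexity of temporal constraint satisfaction problems. \emph{J. ACM} 70, 2023.

\bibitem{Bul} A.~A.~Bulatov.
A dichotomy theorem for nonuniform CSPs. \emph{Proc. FOCS}, 2017.

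\bibitem{CFL} A.~K.~Chandra, M.~L.~Furst, and R.~J.~Lipton.
Multi-party protocols. \emph{Proc. STOC}, 1983.

\bibitem{FV} T.~Feder and M.~Y.~Vardi.
The computational structure of monotone monadic SNP and constraint satisfaction: a study through
Datalog and group theory. \emph{SIAM J. Comput.} 28, 1998.

\bibitem{GJKMP} P.~Gillibert, J.~Jonu\v{s}as, M.~Kompatscher, A.~Mottet, and M.~Pinsker.
When symmetries are not enough: a hierarchy of hard constraint satisfaction problems.
\emph{SIAM J. Comput.} 51, 2022. arXiv:2002.07054.

\bibitem{GR} S.~Guzm\'an-Pro and J.~Rydval.
The polynomial hierarchy and $\omega$-categorical CSPs. arXiv:2604.24539, 2026.

\bibitem{HJ} A.~W.~Hales and R.~I.~Jewett.
Regularity and positional games. \emph{Trans. Amer. Math. Soc.} 106, 1963.

\bibitem{KP} L.~Karl and M.~Pinsker.
Automatic continuity for projective clone homomorphisms. arXiv:2611.14490, 2026.

\bibitem{Lad} R.~E.~Ladner.
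On the structure of polynomial time reducibility. \emph{J. ACM} 22, 1975.

\bibitem{Mac} D.~Macpherson.
Interpreting groups in $\omega$-categorical structures. \emph{J. Symb. Log.} 56, 1991.

\bibitem{Zhuk} D.~Zhuk.
A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67, 2020.

\end{thebibliography}
\end{document}
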